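\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\let\Re=\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Ps}{P_{\mathrm{s}}}

\begin{document}
\title[Wave equation with singular spectrum]{Wave equation with singular spectrum: upper bounds on transport and ballistic motion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the propagation of waves from above in terms of spectral measures alone, in every dimension. For Schr\"odinger and wave equations with stationary potentials, we prove that the singular part of a solution never travels ballistically. On the lattice, we also bound the transport exponents by the generalized dimensions of the density of states. For an arbitrary bounded nonnegative potential, we show that the mean speed of a wave is at most the information dimension of its spectral measure. Finally, we construct $q\in L^2(\R^+)$ for which singular continuous waves do travel at full speed. This answers a question of Denisov.
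\end{abstract}

\section{Introduction}

Our subject is the long-time behavior of solutions to
\begin{equation}\label{wave}
y_{tt}=-Hy,\qquad H=-\Delta+q,
\end{equation}
and to the Schr\"odinger equation $i\psi_t=H\psi$. The potential $q$ is real and independent of time. The space variable runs over $\R^+$ (with the Dirichlet condition), $\R^d$, or $\Z^d$. On the lattice, $(\Delta f)(n)=\sum_{|m-n|=1}(f(m)-f(n))$. The relevant groups are $e^{-it\sqrt{H_+}}$, where $H_+=HP_{[0,\infty)}$, and $e^{-itH}$. For $q=0$ the motion is ballistic: at time $t$ the solution lives at distance of order $t$ from the origin.

Denisov \cite{D1} proved that for $q\in L^2(\R^+)$ the absolutely continuous part of $e^{it\sqrt{H_+}}f$ is still ballistic for most times. Later work on this part includes \cite{BD,DY}. He left open whether the singular part can be ballistic too. This is a case of a general problem: how much does the spectral measure restrict the speed of a wave?

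Lower bounds are well understood. By the theorem of Guarneri, Combes and Last \cite{G,C,L}, an $\alpha$-continuous spectral measure forces spreading over distances at least $t^{\alpha/d}$, on time average. In the other direction, Simon \cite{S} showed that point spectrum excludes ballistic motion. However, point spectrum and zero-dimensional spectrum allow motion that is almost ballistic \cite{DJLS,L}. The known power-law upper bounds use additional structure, such as transfer matrices in one dimension \cite{KKL,DT} or self-similarity \cite{GS}. See \cite{DMY} for a survey of ballistic transport.

We prove upper bounds that use nothing but spectral measures. For a stationary potential on $\Z^d$ and $\psi(0)=\delta_0$, the basic one is
\begin{equation}\label{intro}
\EE\sum_n |n|\,|\psi(n,t)|^2\le 32d\int_0^t\EE\,\Lambda(\mu_0,s)\,ds .
\end{equation}
Here $\Lambda(\mu_0,s)$ is the length of the spectrum of $\delta_0$ as seen at resolution $1/s$, and it tends to zero when $\mu_0$ is singular. The main results are the following.
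\begin{itemize}
\item[1.] For stationary potentials in any dimension, \emph{only the absolutely continuous part of a solution can be ballistic} (Theorems \ref{mean} and \ref{as}). In such media this extends Simon's theorem from point spectrum to all singular spectrum.
\item[2.] The transport exponents obey $\beta^\pm(p)\le D^\pm(1-p)$ for $0<p\le1$, where $D^\pm$ are the generalized dimensions of the density of states (Theorem \ref{moments}). Equality was predicted for critical quasiperiodic chains by Pi\'echon \cite{Pi}, and the reverse bound for the critical almost Mathieu operator is in \cite{BGS}.
\item[3.] Without stationarity, the logarithmic mean of the speed of a wave is at most the information dimension of its spectral measure. The constant in this inequality is sharp (Theorem \ref{speed}).
\item[4.] There is $q\in L^2(\R^+)$ with singular continuous spectrum for which every wave travels with speed one (Theorem \ref{example}). So the answer to Denisov's question is that the singular part can be ballistic.
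\end{itemize}

The idea behind \eqref{intro} is Landauer's principle that a bond carries a bounded current per unit of energy. In one dimension, where the current operator is trace class, it is known that a nonzero flux forces absolutely continuous spectrum; see \cite{ABJ}. We use the principle quantitatively, in each energy window separately, and this works in all dimensions. The example in item 4 is a frequency-selective version of Pearson's construction \cite{Pe}. Singular continuous spectrum for $L^2$ potentials was found earlier in \cite{D2,K,KS}; the new feature here is the dynamics.

Section 2 contains the estimate for the flux through a boundary. Sections 3 and 4 apply it to stationary potentials. In Section 5 we bound the speed of an individual wave, and in Section 6 we construct the example. Three auxiliary facts are placed in the Appendix.

Inner products are linear in the second argument. We write $P_A$ for the spectral projections of $H$, $\Ps$ for the projection onto its singular subspace, and $\mu_f$ for the spectral measure of $f$. On the lattice, $\mu_n=\mu_{\delta_n}$. The Hilbert--Schmidt and trace norms are $\|\cdot\|_{\HS}$ and $\|\cdot\|_{\tr}$, and $\hat f(k)=\int f(x)e^{ikx}dx$.

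\section{Flux through a boundary: some preliminaries}

\subsection{The length of a measure}

\begin{definition}
Let $I(k,s)=[k-1/s,k+1/s]$. For a finite positive measure $\mu$ on $\R$ and $s>0$, put
\[
\Lambda(\mu,s)=\int_\R\min\{1,s\mu(I(k,s))\}\,dk .
\]
\end{definition}

\begin{lemma}\label{length}
We have $\Lambda(\mu,s)\le2\mu(\R)$ and $\limsup_{s\to\infty}\Lambda(\mu,s)\le|\{\mu'>0\}|$. In particular, $\Lambda(\mu,s)\to0$ if $\mu$ is singular.
\end{lemma}
\begin{proof}
The first bound holds because $\int s\mu(I(k,s))dk=2\mu(\R)$. Since $\Lambda$ is subadditive in $\mu$, we can treat the two parts of $\mu$ separately. If $\mu$ is absolutely continuous, then $s\mu(I(\cdot,s))\to2\mu'$ in $L^1$, so $\Lambda\to\int\min\{1,2\mu'\}$. If $\mu$ is singular, take a compact Lebesgue null set $K$ with $\mu(\R\setminus K)<\epsilon$. Then
\[
\Lambda(\mu,s)\le|\{k:\dist(k,K)\le1/s\}|+2\epsilon ,
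\]
and the first term tends to zero.
\end{proof}

\subsection{One commutator estimate}

In this subsection $H$ is any self-adjoint operator and $\theta$ is a Hilbert--Schmidt operator with $0\le\theta\le1$. For a bounded interval $I$, put
\[
J_I=i[HP_I,P_I\theta P_I].
\]
This is the current through the boundary of $\theta$ at energies in $I$. Assume that
\begin{equation}\label{rankone}
i[H,\theta]=\sum_j|\phi_j\rangle\langle\psi_j|,\qquad\sum_j\|\phi_j\|\|\psi_j\|<\infty,
\end{equation}
as a form on the domain of $H$.

\begin{lemma}\label{channel}
For $I=I(k,s)$,
\begin{align}
\|sJ_I\|_{\HS}^2&\le\sum_j\min\{1,s\|P_I\phi_j\|\|P_I\psi_j\|\},\label{ch1}\\
\|sJ_I\|_{\HS}^2&\le4\|\theta P_I\|_{\HS}^2.\label{ch2}
\end{align}
\end{lemma}
\begin{proof}
We may replace $H$ by $H-k$ in the definition of $J_I$, and $\|(H-k)P_I\|\le1/s$. This gives \eqref{ch2}. Replacing also $\theta$ by $\theta-\frac12$, we get $\|sJ_I\|\le1$.

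Call $j$ large if $s\|P_I\phi_j\|\|P_I\psi_j\|>1$. Let $N$ be the number of large indices, and let $\Pi$ be the projection onto the span of the corresponding vectors $P_I\phi_j$. Since $\|sJ_I\|\le1$, we have $\|\Pi sJ_I\|_{\HS}^2\le N$. The large terms of $J_I=\sum_j|P_I\phi_j\rangle\langle P_I\psi_j|$ are annihilated by $1-\Pi$. Therefore
\[
\|(1-\Pi)sJ_I\|_{\HS}^2\le\|(1-\Pi)sJ_I\|_{\tr}\le\sum_{j\text{ not large}}s\|P_I\phi_j\|\|P_I\psi_j\|.
\]
Adding the two bounds proves \eqref{ch1}.
\end{proof}
The last step can also be deduced from Rotfel'd's inequality \cite{R}.

\begin{lemma}\label{comm}
Suppose that $|F|\le1$ and $|F(E)-F(E')|\le t|E-E'|$ on the spectrum of $H$. Then
\[
\|[F(H),\theta]\|_{\HS}^2\le8\int_0^t\int_\R\|sJ_{I(k,s)}\|_{\HS}^2\,dk\,ds .
\]
\end{lemma}
\begin{proof}
Left and right multiplication by the projections $P_A$ define commuting spectral resolutions on the Hilbert--Schmidt class. Let $\sigma$ be the joint spectral measure of $\theta$, so that $\sigma(A\times A')=\|P_A\theta P_{A'}\|_{\HS}^2$. With $u=|E-E'|$,
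\[
\|[F(H),\theta]\|_{\HS}^2=\int|F(E)-F(E')|^2d\sigma,\qquad\|J_I\|_{\HS}^2=\int_{I\times I}u^2d\sigma .
\]
If $u\le1/s$, the set of $k$ for which $E,E'\in I(k,s)$ has measure at least $1/s$. Hence
\begin{align*}
|F(E)-F(E')|^2\le\min\{4,t^2u^2\}&=8u^2\int_0^{t/2}s\,\chi_{u\le1/s}\,ds\\
&\le8u^2\int_0^ts^2\int_\R\chi_{E,E'\in I(k,s)}\,dk\,ds .
\end{align*}
Integrate against $\sigma$.
\end{proof}

\subsection{Escape from a finite set}

For $B\subset\Z^d$, let $\partial B$ be the set of nearest-neighbor pairs $(m,n)$ with $m\in B$ and $n\notin B$.

\begin{theorem}\label{escape}
For every real potential on $\Z^d$, every finite $B$ and every $t>0$,
\[
\sum_{m\in B,\ n\notin B}|\langle\delta_n,e^{-itH}\delta_m\rangle|^2\le8\sum_{(m,n)\in\partial B}\int_0^t\bigl(\Lambda(\mu_m,s)+\Lambda(\mu_n,s)\bigr)ds .
\]
\end{theorem}
\begin{proof}
Take $\theta=\chi_B$. By unitarity, the left side equals $\frac12\|[e^{-itH},\theta]\|_{\HS}^2$. Each pair $(m,n)\in\partial B$ contributes two terms to \eqref{rankone}, namely $|\delta_m\rangle\langle\delta_n|$ and $|\delta_n\rangle\langle\delta_m|$ with unimodular coefficients. Apply Lemma \ref{comm}, the bound \eqref{ch1}, and
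\[
\min\{1,s\sqrt{ab}\}\le\min\{1,sa\}+\min\{1,sb\}.\qedhere
\]
\end{proof}

\section{Stationary potentials: absence of ballistic motion}

A potential on $\Z^d$ or $\R^d$ is called stationary if it is a measurable family $q_\omega$ with $q_{T_n\omega}(x)=q_\omega(x+n)$. Here $\{T_n\}$ is a measure preserving action of $\Z^d$ on a probability space. This covers random, quasiperiodic, limit periodic and substitution potentials. On $\R^d$ we assume that $q$ is uniformly bounded; on $\Z^d$ we assume nothing more. The projections $P_A$ and $\Ps$ are measurable and covariant in $\omega$ (see \cite{CL}). We write $\chi_n$ for the indicator of the cell $n$, which is the site $n$ on the lattice and $n+[0,1)^d$ in the continuum.

The main result of this section is

\begin{theorem}\label{mean}
Let $q$ be a stationary potential on $\Z^d$ or $\R^d$, $d\ge1$. Let $U_t$ be either $e^{-itH}$ or $e^{-it\sqrt{H_+}}$. Then for every square summable $f$ and every $v>0$,
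\[
\lim_{t\to\infty}\EE\,\|\chi_{|x|>vt}\,U_t\Ps f\|^2=0 .
\]
\end{theorem}
\begin{proof}
Fix $R>1$, and put $K=[-R,0]\cup[1/R,R]$ and $Q=\Ps P_K$. Since $Q\to\Ps$ strongly as $R\to\infty$, we may replace $\Ps$ by $Q$. By density and linearity, we may assume that $f$ is supported in one cell. By stationarity, it then suffices to prove that for every $v>0$
\[
p(t):=\EE\,\|\chi_{|x|>vt}\,U_tQ\chi_0\|_{\HS}^2\to0 .
\]
The constants below depend only on $d$, $R$ and, in the continuum, $\sup|q|$.

Let $L=\lfloor vt/(2\sqrt d)\rfloor$ and $B=\{0,\dots,L-1\}^d$. On the lattice take $\theta=\chi_B$. In the continuum take $\theta(x)=\max\{0,1-\dist(x,[0,L]^d)\}$. If $n\in B$ and $t$ is large, then $\theta=1$ on the cell $n$, and $\theta(x)=0$ for $|x-n|>vt$. So
\[
\chi_{|x-n|>vt}\,U_tQ\chi_n=\chi_{|x-n|>vt}\,[U_tQ,\theta]\chi_n .
\]
Sum the squares of the norms over $n\in B$, and split the commutator into blocks with respect to $Q$. We get
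\begin{equation}\label{split}
L^dp(t)\le\EE\|[U_tQ,\theta]\|_{\HS}^2=\EE\|[U_t,Q\theta Q]\|_{\HS}^2+\EE\|[Q,\theta]\|_{\HS}^2 .
\end{equation}
We will show that both terms are $o(L^d)$.

The numbers $w(n)=\EE\|\chi_nQ\chi_0\|_{\HS}^2$ are summable; in the continuum this follows from Lemma \ref{local}. The block $\chi_{m+n}[Q,\theta]\chi_m$ vanishes if $\theta$ equals the same constant on both cells. For given $n$, this fails for at most $C\min\{L^d,(1+|n|)L^{d-1}\}$ values of $m$. Hence
\[
L^{-d}\,\EE\|[Q,\theta]\|_{\HS}^2\le C\sum_nw(n)\min\{1,(1+|n|)/L\}\to0 .
\]

For the first term in \eqref{split}, we apply Section 2 to the restriction of $H$ to $\Ran Q$ and to the operator $Q\theta Q$. We have
\[
i[HQ,Q\theta Q]=\sum_n(Q\chi_nD_n+D_n^*\chi_nQ),
\]
where the sum runs over at most $CL^{d-1}$ cells. On the lattice these are the sites $n\notin B$ adjacent to $B$, and $D_n=i\chi_nH\theta Q$. In the continuum they are the cells meeting the support of $\nabla\theta$, and $D_n=-i\chi_n\nabla\theta\cdot\nabla Q$. In both cases $\|\chi_nQ\|_{\HS}+\|D_n\|_{\HS}\le C$, again by Lemma \ref{local}.

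Let $\{e_{0,j}\}_j$ be an orthonormal basis of $\Ran\chi_0$, and let $e_{n,j}$ be its translates. Then
\[
Q\chi_nD_n=\sum_j|\phi_{n,j}\rangle\langle\psi_{n,j}|,\qquad\phi_{n,j}=Qe_{n,j},\quad\psi_{n,j}=D_n^*e_{n,j},
\]
and $\sum_j(\|\phi_{n,j}\|^2+\|\psi_{n,j}\|^2)\le C$. So \eqref{rankone} holds. For $0<\lambda\le1$ we have
\[
\min\{1,s\sqrt{ab}\}\le\lambda sb+\lambda^{-1}\min\{1,sa\}.
\]
Use this in \eqref{ch1} with $a=\|P_I\phi_{n,j}\|^2$ and $b=\|P_I\psi_{n,j}\|^2$. By stationarity,
\[
\EE\int_\R\|sJ_{I(k,s)}\|_{\HS}^2dk\le CL^{d-1}\bigl(\lambda+\lambda^{-1}\eta(s)\bigr),\qquad\eta(s)=\EE\sum_j\Lambda(\mu_{Qe_{0,j}},s).
\]
The measures $\mu_{Qe_{0,j}}$ are singular, and their total masses have a bounded sum. By Lemma \ref{length} and dominated convergence, $\eta$ is bounded and $\eta(s)\to0$.

Both $E$ and $\sqrt{E_+}$ are Lipschitz on $K$. So Lemma \ref{comm} gives
\[
\EE\|[U_t,Q\theta Q]\|_{\HS}^2\le CL^{d-1}\int_0^{Ct}\bigl(\lambda+\lambda^{-1}\eta(s)\bigr)ds .
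\]
Since $t/L$ is bounded and $\lambda$ is arbitrary, this is $o(L^d)$.
\end{proof}

For the lattice Schr\"odinger equation we can pass to an almost sure statement.

\begin{theorem}\label{as}
Let $q$ be a stationary potential on $\Z^d$. With probability one, the following holds for all $f\in\Ran\Ps$. For every $v>0$, we have $\|\chi_{|n|>vt}e^{-itH}f\|\to0$. If also $\sum|n|^2|f(n)|^2<\infty$, then
\[
\lim_{t\to\infty}\frac1{t^2}\sum_n|n|^2\,|(e^{-itH}f)(n)|^2=0 .
\]
\end{theorem}
\begin{proof}
Let $X$ be one of the coordinates and $V=i[H,X]$. Then $\|V\|\le2$, and on the domain of $X$
\begin{equation}\label{heis}
e^{itH}Xe^{-itH}=X+tV_t,\qquad V_t=\frac1t\int_0^te^{isH}Ve^{-isH}ds .
\end{equation}
Since $[X,V]$ is bounded, \eqref{heis} gives $\|[X,V_t]\|\le C(1+t)$. Therefore $\|X^2e^{-itH}h\|\le C(R+t)^2\|h\|$ for $h$ supported in $|n|\le R$, $R\ge1$.

Put $g=\Ps\delta_0$ and $g_R=\chi_{|n|\le R}\,g$. Then
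\begin{gather*}
\|V_tg\|\le2\|g-g_R\|+R/t+\|Xe^{-itH}g_R\|/t,\\
\|Xe^{-itH}g_R\|^2\le v^2t^2+C(R+t)^2\bigl(\|\chi_{|n|>vt}e^{-itH}g\|+\|g-g_R\|\bigr).
\end{gather*}
Take expectations. Let $t\to\infty$ using Theorem \ref{mean}, then let $R\to\infty$ and $v\to0$. We obtain
\begin{equation}\label{vzero}
\EE\|V_tg\|^2\to0 .
\end{equation}

The essentially bounded covariant families of operators form a von Neumann algebra with the faithful normal trace $\tau(A)=\EE\langle\delta_0,A\delta_0\rangle$. Fix $t_0>0$ and put
\[
a=\Ps V_{t_0}^2\Ps,\qquad\alpha(A)=e^{it_0H}Ae^{-it_0H},\qquad a_N=\frac1N\sum_{j=0}^{N-1}\alpha^j(a).
\]
Thus $0\le a_N\le4$ and $\tau(a)=\EE\|V_{t_0}g\|^2$. Since $V_{Nt_0}$ is the average of the operators $\alpha^j(V_{t_0})$, convexity gives $\|V_{Nt_0}g\|\le\|a_N^{1/2}\delta_0\|$. Let $e$ be the projection from Lemma \ref{yeadon}. For all $N$,
\[
\|a_N^{1/2}\delta_0\|\le\sqrt{C\lambda}+2\|(1-e)\delta_0\|,\qquad\EE\|(1-e)\delta_0\|^2\le C\tau(a)/\lambda .
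\]
Also $\|V_t-V_{Nt_0}\|\le4t_0/t$ for $Nt_0\le t<(N+1)t_0$. Consequently, for every $\lambda>0$,
\[
\EE\limsup_{t\to\infty}\|V_tg\|^2\le C\bigl(\lambda+\tau(a)/\lambda\bigr).
\]
Let $t_0\to\infty$ using \eqref{vzero}, and then let $\lambda\to0$. We see that $V_t\Ps\delta_0\to0$ almost surely. By covariance and boundedness, $V_t\Ps\to0$ strongly with probability one.

The second claim now follows from \eqref{heis}. For the first, take a finitely supported $h$. By \eqref{heis},
\[
\limsup_{t\to\infty}\|\chi_{|X|>vt}e^{-itH}f\|\le\|f-h\|+v^{-1}\limsup_{t\to\infty}\|V_th\|\le(1+2/v)\|f-h\|,
\]
and the right side can be made arbitrarily small.
\end{proof}

\begin{remark}
For $d=1$, absolutely continuous spectrum implies ballistic motion on time average \cite{G,L}. So the two properties are equivalent for ergodic operators on $\Z$. Last's almost Mathieu examples \cite{L} show that no rate can be added to Theorem \ref{as}. The example of Section 6 shows that the conclusion of Theorem \ref{mean} can fail for a potential that is not stationary.
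\end{remark}

\section{Transport exponents and the density of states}

Let $q$ be a stationary potential on $\Z^d$, and let $\mathcal N=\EE\mu_0$ be its density of states. Define
\[
M_p(t)=\EE\sum_n|n|^p\,|\langle\delta_n,e^{-itH}\delta_0\rangle|^2,\qquad\mathcal N_j(T)=\mathcal N\bigl([j/T,(j+1)/T)\bigr).
\]

\begin{theorem}\label{moments}
In every dimension,
\begin{equation}\label{m1}
M_1(t)\le32d\int_0^t\EE\,\Lambda(\mu_0,s)\,ds .
\end{equation}
Moreover, for $0<p\le1$ and $T\ge2$,
\begin{equation}\label{mp}
\sup_{0\le t\le T}M_p(t)\le C_{p,d}\,\log T\sum_{j:\ \mathcal N_j(T)>0}\mathcal N_j(T)^{1-p}.
\end{equation}
\end{theorem}
\begin{proof}
Let $w(n)=\EE|\langle\delta_n,e^{-itH}\delta_0\rangle|^2$, $B=\{0,\dots,L-1\}^d$ and $\theta=\chi_B$. Then $|\partial B|=2dL^{d-1}$. By stationarity,
\begin{equation}\label{count}
\tfrac12\,\EE\|[e^{-itH},\theta]\|_{\HS}^2=\sum_nw(n)\Bigl(L^d-\prod_{i=1}^d(L-|n_i|)_+\Bigr).
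\end{equation}
Divided by $L^{d-1}$, the bracket tends to $\sum|n_i|\ge|n|$ as $L\to\infty$. So Theorem \ref{escape} and Fatou's lemma give \eqref{m1}.

The bracket in \eqref{count} is also at least $L^{d-1}\min\{|n|_\infty,L\}$. By \eqref{ch1} and \eqref{ch2},
\[
\EE\|sJ_I\|_{\HS}^2\le4dL^{d-1}\min\{1,L\mathcal N(I)\},\qquad I=I(k,s).
\]
The function $\min\{1,Lx\}$ is subadditive. If $s\le T$, each interval $[j/T,(j+1)/T)$ meets $I(k,s)$ for a set of $k$ of measure at most $3/s$. Thus, for $1\le s\le T$,
\[
\EE\int_\R\|sJ_{I(k,s)}\|_{\HS}^2dk\le\frac{12dL^{d-1}}s\,Z,\qquad Z=\sum_j\min\{1,L\mathcal N_j(T)\}\ge1 .
\]
For $s\le1$, the same integral is at most $CL^{d-1}$ by \eqref{ch1} and Lemma \ref{length}. Lemma \ref{comm} and \eqref{count} now yield, for $t\le T$,
\begin{equation}\label{trunc}
\sum_nw(n)\min\{|n|_\infty,L\}\le C\log T\sum_j\min\{1,L\mathcal N_j(T)\}.
\end{equation}
For $p=1$, let $L\to\infty$. For $p<1$, multiply \eqref{trunc} by $L^{p-2}$ and sum over $L\ge1$, using
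\[
\sum_LL^{p-2}\min\{r,L\}\ge r^p,\qquad\sum_LL^{p-2}\min\{1,Lx\}\le C_px^{1-p}
\]
for integers $r\ge0$ and $0\le x\le1$.
\end{proof}

\begin{remark}
By \eqref{m1} and Lemma \ref{length},
\[
\limsup_{t\to\infty}M_1(t)/t\le32d\,\EE|\{\mu_0'>0\}| .
\]
So the ballistic speed is controlled by the Lebesgue measure of the absolutely continuous spectrum.
\end{remark}

\begin{remark}
Let $\beta^\pm(p)$ be the upper and lower limits of $\log M_p(T)/(p\log T)$. Let $D^\pm(1-p)$ be the same limits with $M_p(T)$ replaced by the sum in \eqref{mp}. These are the generalized dimensions of $\mathcal N$. Then
\[
\beta^\pm(p)\le D^\pm(1-p),\qquad0<p\le1,
\]
with or without time averaging of $M_p$. For a bounded potential, the case $p=1$ says that the exponent of the mean displacement is at most the box-counting dimension of the spectrum.

For the critical almost Mathieu operator with a frequency of Roth type, Bellissard, Guarneri and Schulz-Baldes \cite{BGS} proved the reverse inequality for the time-averaged moments with $0<p<1$. Together, the two bounds give Pi\'echon's relation $\beta^\pm(p)=D^\pm(1-p)$ in that setting.
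\end{remark}

\section{The speed of an individual wave}

We now drop stationarity. For a probability measure $\nu$ on $\R$, its entropy at resolution $1/T$ is
\[
S(\nu,T)=\sum_jp_j\log(1/p_j),\qquad p_j=\nu\bigl([j/T,(j+1)/T)\bigr).
\]
The lower and upper limits of $S(\nu,T)/\log T$ are the information dimensions of $\nu$.

Let $q\ge0$ be bounded on $\R^d$ or $\R^+$. Take $f$ in the form domain of $H$ with $\|f\|=1$ and $\int|x||f|^2dx<\infty$. Let $y$ solve \eqref{wave} with $y(0)=0$ and $y_t(0)=f$. Its energy equals one, and the mean distance of the energy from the origin is
\[
r(t)=\int|x|\bigl(|y_t|^2+|\nabla y|^2+q|y|^2\bigr)dx .
\]

\begin{theorem}\label{speed}
Let $\nu$ be the spectral measure of $f$ for $\sqrt H$. There is $C$ such that
\begin{equation}\label{sp}
\int_1^T\frac{r(t)}t\,\frac{dt}t\le S(\nu,T)+C,\qquad T\ge1 .
\end{equation}
\end{theorem}
\begin{proof}
We need the following abstract inequality.

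\begin{lemma}\label{entropy}
Let $A$ be self-adjoint, and let $g$ be a unit vector in its domain with spectral measure $\mu$. Let $\|V\|\le1$, $g_t=e^{-itA}g$ and $v(t)=\langle g_t,Vg_t\rangle$. Then, with an absolute constant $C$,
\[
\Bigl|\int_1^T\frac{v(t)-v(-t)}{2t}\,dt\Bigr|\le S(\mu,T)+2\|Ag\|+C,\qquad T\ge1 .
\]
\end{lemma}
\begin{proof}
Fix an even smooth $\zeta$ with $\chi_{[-1,1]}\le\zeta\le\chi_{[-2,2]}$, and put
\[
\Gamma=\int_0^\infty\zeta(t/T)\bigl(|g_t\rangle\langle g_t|-|g_{-t}\rangle\langle g_{-t}|\bigr)\frac{dt}{2t}.
\]
Since $\|g_t-g_{-t}\|\le2t\|Ag\|$, this converges in trace norm. The integral in the lemma differs from $\tr(V\Gamma)$ by at most $2\|Ag\|+\log2$. So it suffices to show that $\|\Gamma\|_{\tr}\le S(\mu,T)+C$.

Identify the cyclic subspace of $g$ with $L^2(\mu)$. Then $i\Gamma$ has the kernel $h(T(E-E'))$, where
\[
h(u)=\int_0^\infty\zeta(t)\sin(tu)\,\frac{dt}t .
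\]
Here $h'$ is a Schwartz function and $h(\pm\infty)=\pm\pi/2$. So for each integer $l$ there is a function $h_l$ that equals $h-\frac\pi2\sgn l$ on $[l-1,l+1]$ and satisfies $\|\hat h_l\|_1\le C(1+|l|)^{-2}$.

Let $I_j=[j/T,(j+1)/T)$ and $p_j=\mu(I_j)$. On $I_j\times I_m$ our kernel equals
\[
\tfrac\pi2\sgn(j-m)+h_{j-m}(T(E-E')).
\]
Fourier inversion writes the second term as an integral of rank one kernels. Its trace norm is therefore at most $C(1+|j-m|)^{-2}\sqrt{p_jp_m}$, and these numbers have a bounded sum. The first terms together form the matrix $\frac\pi2\sgn(j-m)\sqrt{p_jp_m}$ in the basis of normalized indicators of the $I_j$. By Lemma \ref{sign}, its trace norm is at most $S(\mu,T)+5/2$.
\end{proof}

The pair $(y_t,\sqrt Hy)=(\cos(t\sqrt H)f,\sin(t\sqrt H)f)$ equals $e^{-itA}(f,0)$, where
\[
A=\begin{pmatrix}0&-i\sqrt H\\ i\sqrt H&0\end{pmatrix}.
\]
The spectral measure $\mu$ of $(f,0)$ is the even symmetrization of $\nu$. So $S(\mu,T)\le S(\nu,T)+2\log2$.

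The local energy identity, applied to truncations of the weight $|x|$, gives
\[
r'(t)=-2\Re\int\overline{y_t}\;\frac x{|x|}\cdot\nabla y\,dx .
\]
Since $q\ge0$, we have $\|\nabla y\|\le\|\sqrt Hy\|$. Hence the right side is the quadratic form of a fixed contraction $V$ evaluated at $(y_t,\sqrt Hy)$. The function $r$ is even, so $r'$ is odd. By Lemma \ref{entropy},
\[
\int_1^T\frac{r(t)}{t^2}dt\le r(1)+\int_1^T\frac{r'(t)}t\,dt\le S(\nu,T)+C .\qedhere
\]
\end{proof}

In particular, $\liminf r(t)/t$ is at most the lower information dimension of $\nu$. The coefficient of $S$ in \eqref{sp} cannot be lowered: for $q=0$ on $\R^+$ and $f\in C_c^\infty(0,\infty)$, both sides equal $\log T+O(1)$.

\begin{remark}
Suppose that $\int_1^T(1-r(t)/t)\,dt/t$ is bounded above. Then $\nu$ is absolutely continuous. Indeed, let $w_T$ be the step function equal to $Tp_j$ on the $j$-th interval. By \eqref{sp}, $\int w_T\log w_T=\log T-S(\nu,T)$ is bounded above. As $\nu$ has a finite second moment, the $w_T$ are uniformly integrable, and they converge weakly to $\nu$. So a wave with a singular component cannot satisfy $r(t)\ge t-Ct/\log^2t$.
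\end{remark}

\begin{remark}
For any real potential on $\Z^d$, Lemma \ref{entropy} applies to $H$, $\delta_0$ and the commutator $i[H,|n|]$, whose norm is at most $2d$. It gives
\[
\int_1^T\sum_n|n|\,|\langle\delta_n,e^{-itH}\delta_0\rangle|^2\,\frac{dt}{t^2}\le2d\,S(\mu_0,T)+C .
\]
\end{remark}

\section{Ballistic singular waves for an $L^2(\R^+)$ potential}

In this section we answer the question from \cite{D1}.

\begin{theorem}\label{example}
There is a smooth $q\ge0$ with $q\in L^2(\R^+)$ and $q(x)\to0$ such that $H$ has a nontrivial singular continuous subspace and
\begin{equation}\label{front}
\lim_{t\to+\infty}\int_{|x-t|>\epsilon t}|(e^{\pm it\sqrt H}f)(x)|^2dx=0
\end{equation}
for all $f\in L^2(\R^+)$ and $\epsilon>0$.
\end{theorem}
\begin{proof}
The two signs are related by conjugation, so we consider $e^{-it\sqrt H}$.

We begin with a potential $q\ge0$ in $C_c^\infty(0,\infty)$. For $k>0$, let $u$ solve $-u''+qu=k^2u$ with $u(0)=0$ and $u'(0)=1$. The function $z=(u'+iku)e^{-ikx}$ satisfies
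\begin{equation}\label{pruf}
z'=\frac q{2ik}\bigl(z-e^{-2ikx}\bar z\bigr).
\end{equation}
To the right of the support of $q$ it is a constant $R(k)e^{i\vartheta(k)}$. It is classical that $\varphi(x,k)=\sqrt{2/\pi}\,ku/R$ is the kernel of a unitary map $f\mapsto\tilde f$ of $L^2(\R^+)$ that diagonalizes $\sqrt H$. In the variable $k$, the spectral measure has the continuous density
\[
\varrho(k)=\frac{2k^2}{\pi R(k)^2}.
\]
To the right of the support, $\varphi=\sqrt{2/\pi}\sin(kx+\vartheta)$. So there we have
\[
e^{-it\sqrt H}f=h_1(x-t)+h_2(x+t),\qquad\|h_1\|_{L^2(\R)}=\|h_2\|_{L^2(\R)}=\|f\|.
\]
This implies \eqref{front} for compactly supported $q$.

Next we add one bump. Let $W\ge0$ belong to $C_c^\infty(0,\infty)$, and let $L$ lie to the right of the support of $q$. Put $W_L=W(\cdot-L)$. We mark the objects associated with $q+W_L$ by the index $L$.

\begin{lemma}\label{bump}
{\rm(a)} If $\|W\|_1\le a$, then for all $t$
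\[
\bigl\|\chi_{[a,\infty)}(\sqrt{H_L})\bigl(e^{it\sqrt{H_L}}e^{-it\sqrt H}-1\bigr)\chi_{[a,\infty)}(\sqrt H)\bigr\|\le C\|W\|_1/a .
\]
{\rm(b)} As $L\to\infty$, we have $\varrho_L\to\varrho$ and $\sqrt{\varrho_L}\to\gamma_W\sqrt\varrho$ weakly in $L^1[1,2]$. Here $0<\gamma_W\le1$ depends only on $W$, and for $\|W\|_1\le1$
\[
\gamma_W(k)\le1-\frac{|\hat W(2k)|^2}{16k^2}+C\|W\|_1^3 .
\]
The constants $C$ are absolute.
\end{lemma}
\begin{proof}
(a) Let $f$ and $g$ have compact spectral supports in $[a,\infty)$ for $\sqrt H$ and $\sqrt{H_L}$ respectively. For complex $w$ put $f^w=e^{-w\sqrt H}f$ and $g^w=e^{-w\sqrt{H_L}}g$, and let
\[
Y(w)=\langle\sqrt{H_L}\,g^w,f^w\rangle-\langle g^w,\sqrt Hf^w\rangle .
\]
Direct differentiation gives
\[
\partial_\tau\langle g^{i\tau},f^{i\tau}\rangle=iY(i\tau),\qquad\partial_sY(s+i\tau)=-\langle g^{s+i\tau},W_Lf^{s+i\tau}\rangle .
\]
Since $Y(s+i\tau)\to0$ as $s\to\infty$,
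\begin{equation}\label{cook}
|\langle g^{it},f^{it}\rangle-\langle g,f\rangle|\le\int_0^\infty\!\!\int W_L(x)\int_\R|g^{s+i\tau}(x)|\,|f^{s+i\tau}(x)|\,d\tau\,dx\,ds .
\end{equation}
On the support of $W_L$ we have $|\varphi|\le1$. For $k\ge a$, \eqref{pruf} and Gronwall's inequality give $|\varphi_L|\le e$ there as well. By Plancherel's theorem in $\tau$,
\[
\int_\R|f^{s+i\tau}(x)|^2d\tau=2\pi\int e^{-2sk}\varphi(x,k)^2|\tilde f(k)|^2dk\le Ce^{-2sa}\|f\|^2,
\]
and likewise for $g$. So \eqref{cook} is at most $C\|W\|_1\|f\|\|g\|/a$.

(b) By \eqref{pruf}, crossing the bump replaces $z$ by $\alpha z+\beta e^{-2ikL}\bar z$. The continuous functions $\alpha(k),\beta(k)$ depend only on $W$. Conservation of the Wronskian gives $|\alpha|^2-|\beta|^2=1$, and one iteration of \eqref{pruf} gives $|\beta|=|\hat W(2k)|/(2k)+O(\|W\|_1^2)$. Thus
\[
\varrho_L=\varrho\,\bigl|\alpha+\beta e^{-2ikL-2i\vartheta}\bigr|^{-2}.
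\]
Expand the last factor and its square root in Fourier series in the phase. By the Riemann--Lebesgue lemma, their weak limits are their averages over the phase. The average of $|\alpha+\beta e^{i\phi}|^{-2}$ is $1$. The average $\gamma_W$ of $|\alpha+\beta e^{i\phi}|^{-1}$ is then at most $1$, and it equals $1-|\beta|^2/4+O(|\beta|^4)$.
\end{proof}

We will take $q=\sum_nW_n(\cdot-L_n)$, with disjoint supports and $L_n\ge n$. Let $q_n$ be the sum of the first $n$ bumps, with $q_0=0$. Write $H_n$, $\varrho_n$ and $U_n(t)=e^{-it\sqrt{H_n}}$ for the corresponding objects. Each shape $W_n$ is chosen before $L_n$. We impose finitely many conditions on $L_n$, each of which holds for all large $L_n$.

\smallskip
\emph{Conditions that produce singular spectrum.} The bumps are added in stages $m=1,2,\dots$. Stage $m$ starts with a compact set $G_m\subset[1,2]$ such that $|G_m|\le10^{1-m}$. The first set is $G_1=[1,2]$, and $\int_{G_1}\varrho_0=14/(3\pi)$. Using Lemma \ref{bump}(b), we always require
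\begin{equation}\label{mass}
\Bigl|\int_{G_l}(\varrho_n-\varrho_{n-1})\,dk\Bigr|\le10^{-n}\quad\text{for all sets $G_l$ already defined.}
\end{equation}
In particular $\int_{G_1}\varrho_n\le2$ for all $n$.

To carry out stage $m$, take a real Schwartz function $w$ with $\hat w(2k)=1$ on $G_m$ and $\|w\|_2^2\le C10^{-m}$. This is possible by Plancherel's theorem. Approximate the positive and negative parts of $w$ in $L^1\cap L^2$ by nonnegative test functions, and translate these into $(0,\infty)$. We obtain $w_1,w_2\ge0$ with
\[
\|w_i\|_2^2\le C10^{-m},\qquad|\hat w_1(2k)|^2+|\hat w_2(2k)|^2\ge1/8\quad\text{on }G_m .
\]
Choose $\lambda\in(0,1)$ so small that
\[
\lambda(\|w_i\|_1+\|w_i\|_\infty)\le1/m,\qquad\gamma_{\lambda w_1}\gamma_{\lambda w_2}\le e^{-\lambda^2/1000}\quad\text{on }G_m .
\]
The stage consists of $N=\lceil10^4m\lambda^{-2}\rceil$ pairs of bumps $\lambda w_1,\lambda w_2$. Apply Lemma \ref{bump}(b) to the first bump of a pair with the test function $\gamma_{\lambda w_2}\chi_{G_m}$, and to the second with $\chi_{G_m}$. This shows that the pair can be placed so that $\int_{G_m}\sqrt\varrho$ is multiplied by at most $e^{-\lambda^2/2000}$. So the density $\varrho_n$ at the end of the stage satisfies
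\[
\int_{G_m}\sqrt{\varrho_n}\,dk\le\sqrt2\,e^{-5m}\le10^{-m}.
\]
Put $G_{m+1}=\{k\in G_m:\varrho_n(k)\ge1\}$. Then
\begin{equation}\label{loss}
|G_{m+1}|\le10^{-m},\qquad\int_{G_m\setminus G_{m+1}}\varrho_n\,dk\le10^{-m}.
\end{equation}

Stage $m$ contributes at most $Cm10^{-m}$ to $\|q\|_2^2$. Hence $q\in L^2(\R^+)$. Also $q(x)\to0$ and $\|W_n\|_1\to0$. By \eqref{mass} and \eqref{loss}, for each $m$ and all large $n$,
\[
\int_{G_m}\varrho_n\,dk\ge\frac{14}{3\pi}-\frac29>1 .
\]
Since $q_n=q$ on intervals that exhaust $\R^+$, the measures $\varrho_ndk$ converge vaguely to the spectral measure of $H$ in the variable $k$. The sets $G_m$ are compact and nested. So this measure gives mass at least $1$ to the Lebesgue null set $\bigcap G_m$. Thus $\Ps\ne0$.

\smallskip
\emph{Conditions that produce ballistic motion.} Let $\{f_j\}$ be dense in $L^2(\R^+)$, and let $T_0=0$. Once $q_n$ is defined, choose $T_n\ge T_{n-1}+1$ such that
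\begin{equation}\label{c1}
\|\chi_{|x-t|>t/n}\,U_n(t)f_j\|\le1/n,\qquad t\ge T_n,\quad j\le n .
\end{equation}
Then require $L_{n+1}$ to be so large that
\begin{equation}\label{c2}
\|(U_{n+1}(t)-U_n(t))f_j\|\le2^{-n},\qquad0\le t\le T_n,\quad j\le n .
\end{equation}
This is possible because $H_{n+1}\to H_n$ in the strong resolvent sense as $L_{n+1}\to\infty$.

We claim that for every $f$
\begin{equation}\label{c3}
\omega_n(f):=\sup_t\|(U_{n+1}(t)-U_n(t))f\|\to0 .
\end{equation}
Let $\epsilon_n(a)=\|\chi_{[0,a)}(\sqrt{H_n})f\|$. We have
\[
\|(U_{n+1}-U_n)f\|^2=2\Re\langle f,(1-U_{n+1}^*U_n)f\rangle .
\]
So for fixed $a>0$ and large $n$, Lemma \ref{bump}(a) gives
\[
\omega_n(f)^2\le C\|W_{n+1}\|_1\|f\|^2/a+4\|f\|\bigl(\epsilon_n(a)+\epsilon_{n+1}(a)\bigr).
\]
Since $H_n\to H$ in the strong resolvent sense, $\limsup_n\epsilon_n(a)\le\|P_{[0,a^2]}f\|$. This tends to zero with $a$, because $q\ge0$ and so zero is not an eigenvalue. That proves \eqref{c3}.

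Now let $T_n\le t\le T_{n+1}$ and $j\le n$. Summing \eqref{c2} over the later steps gives $\|(e^{-it\sqrt H}-U_{n+1}(t))f_j\|\le2^{-n}$. Together with \eqref{c1}, this yields
\[
\|\chi_{|x-t|>t/n}\,e^{-it\sqrt H}f_j\|\le1/n+\omega_n(f_j)+2^{-n}\to0 .
\]
By density, \eqref{front} holds for all $f$. Finally, \eqref{front} excludes eigenvalues. So the nontrivial singular subspace is singular continuous.
\end{proof}

\begin{remark}
The singular part may also stay in place, since $L^2$ potentials can have embedded eigenvalues. So square summability alone does not determine its speed. Our bumps are very sparse, and we do not claim the bound $|q(x)|\le C(1+x)^{-1/2}$ that appears in one of the theorems of \cite{D1}.
\end{remark}

\section{Appendix}

Here we collect the auxiliary facts used above.

\begin{lemma}\label{local}
Let $q$ be bounded on $\R^d$ and $K\subset[-R,R]$. Then
\[
\|\chi_nP_K\|_{\HS}+\|\chi_n\nabla P_K\|_{\HS}\le C(d,R,\|q\|_\infty).
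\]
\end{lemma}
\begin{proof}
The kernel of $e^{-H}$ is at most $e^{\|q\|_\infty}$ times the free heat kernel. Also $\|\chi_nP_K\|_{\HS}\le e^R\|\chi_ne^{-H}\|_{\HS}$. This bounds the first term. Let $\tilde\chi_n$ be the indicator of the cell $n$ together with the adjacent cells. Caccioppoli's inequality states that
\[
\|\chi_n\nabla g\|^2\le C\bigl(\|\tilde\chi_ng\|^2+\|\tilde\chi_nHg\|^2\bigr).
\]
Sum it over an orthonormal basis of $\Ran P_K$, and use $\|\tilde\chi_nHP_K\|_{\HS}\le R\|\tilde\chi_nP_K\|_{\HS}$.
\end{proof}

The next statement is a special case of Yeadon's maximal ergodic theorem \cite{Y}.

\begin{lemma}\label{yeadon}
Let $\mathcal M$ be a von Neumann algebra with a faithful normal finite trace $\tau$, and let $\alpha$ be a trace preserving automorphism. For every $a\in\mathcal M$, $a\ge0$, and every $\lambda>0$ there is a projection $e\in\mathcal M$ such that
\[
\tau(1-e)\le C\tau(a)/\lambda,\qquad\Big\|e\,\frac1N\sum_{j=0}^{N-1}\alpha^j(a)\,e\Big\|\le C\lambda\quad\text{for all }N .
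\]
The constant $C$ is absolute.
\end{lemma}

The last lemma is a weighted form of the familiar logarithmic growth of triangular truncation; see \cite{GK}.

\begin{lemma}\label{sign}
Let $p_j\ge0$ and $\sum p_j\le1$. The matrix $\Sigma_{jm}=\sgn(j-m)\sqrt{p_jp_m}$ satisfies
\[
\frac\pi2\|\Sigma\|_{\tr}\le\sum_jp_j\log(1/p_j)+\frac52 .
\]
\end{lemma}
\begin{proof}
By lower semicontinuity of the trace norm, we may assume that the matrix is finite. The principal minors of the matrix $\sgn(j-m)$ equal $1$ in even order and $0$ in odd order. So
\[
D(\lambda):=\det(1+\Sigma/\lambda)=\frac12\Bigl(\prod_j(1+p_j/\lambda)+\prod_j(1-p_j/\lambda)\Bigr).
\]
Since $\Sigma$ is real and antisymmetric, we also have $D(\lambda)=\prod_l(1+s_l^2/\lambda^2)^{1/2}$, where $s_l$ are its singular values. Hence
\[
\frac\pi2\|\Sigma\|_{\tr}=\int_0^\infty\log D(\lambda)\,d\lambda .
\]
For $\lambda\ge1$, we use $D\le\cosh(1/\lambda)\le e^{1/(2\lambda^2)}$, which contributes at most $1/2$. For $\lambda\le1$, we use $D\le\prod(1+p_j/\lambda)$ and
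\[
\int_0^1\log(1+p/\lambda)\,d\lambda=p\log(1/p)+(1+p)\log(1+p)\le p\log(1/p)+2p .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABJ} J. Asch, O. Bourget, A. Joye, On stable quantum currents, J. Math. Phys. 61 (2020), 092104.

\bibitem{BGS} J. Bellissard, I. Guarneri, H. Schulz-Baldes, Phase-averaged transport for quasi-periodic Hamiltonians, Comm. Math. Phys. 227 (2002), 515--539.

\bibitem{BD} R. Bessonov, S. Denisov, Szeg\H o condition, scattering, and vibration properties of Krein strings, Invent. Math. 234 (2023), 291--373.

\bibitem{CL} R. Carmona, J. Lacroix, Spectral Theory of Random Schr\"odinger Operators, Birkh\"auser, 1990.

\bibitem{C} J.-M. Combes, Connections between quantum dynamics and spectral properties of time-evolution operators, in: Differential Equations with Applications to Mathematical Physics, Academic Press, 1993, 59--68.

\bibitem{DMY} D. Damanik, T. Malinovitch, G. Young, What is ballistic transport?, arXiv:2403.19618.

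\bibitem{DT} D. Damanik, S. Tcheremchantsev, Upper bounds in quantum dynamics, J. Amer. Math. Soc. 20 (2007), 799--827.

\bibitem{DJLS} R. del Rio, S. Jitomirskaya, Y. Last, B. Simon, Operators with singular continuous spectrum, IV, J. Anal. Math. 69 (1996), 153--200.

\bibitem{D1} S. Denisov, Wave equation with slowly decaying potential: asymptotics of solution and wave operators, arXiv:0908.3210.

\bibitem{D2} S. Denisov, On the coexistence of absolutely continuous and singular continuous components of the spectral measure for some Sturm--Liouville operators with square summable potential, J. Differential Equations 191 (2003), 90--104.

\bibitem{DY} S. Denisov, G. Young, Wave operators for Jacobi matrices, arXiv:2604.18442.

\bibitem{GK} I. Gohberg, M. Krein, Theory and Applications of Volterra Operators in Hilbert Space, Amer. Math. Soc., 1970.

\bibitem{G} I. Guarneri, Spectral properties of quantum diffusion on discrete lattices, Europhys. Lett. 10 (1989), 95--100.

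\bibitem{GS} I. Guarneri, H. Schulz-Baldes, Upper bounds for quantum dynamics governed by Jacobi matrices with self-similar spectra, Rev. Math. Phys. 11 (1999), 1249--1268.

\bibitem{KKL} R. Killip, A. Kiselev, Y. Last, Dynamical upper bounds on wavepacket spreading, Amer. J. Math. 125 (2003), 1165--1198.

\bibitem{KS} R. Killip, B. Simon, Sum rules and spectral measures of Schr\"odinger operators with $L^2$ potentials, Ann. of Math. 170 (2009), 739--782.

\bibitem{K} A. Kiselev, Imbedded singular continuous spectrum for Schr\"odinger operators, J. Amer. Math. Soc. 18 (2005), 571--603.

\bibitem{L} Y. Last, Quantum dynamics and decompositions of singular continuous spectra, J. Funct. Anal. 142 (1996), 406--445.

\bibitem{Pe} D. Pearson, Singular continuous measures in scattering theory, Comm. Math. Phys. 60 (1978), 13--36.

\bibitem{Pi} F. Pi\'echon, Anomalous diffusion properties of wave packets on quasiperiodic chains, Phys. Rev. Lett. 76 (1996), 4372--4375.

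\bibitem{R} S. Rotfel'd, Remarks on the singular numbers of a sum of completely continuous operators, Funct. Anal. Appl. 1 (1967), 252--253.

\bibitem{S} B. Simon, Absence of ballistic motion, Comm. Math. Phys. 134 (1990), 209--212.

\bibitem{Y} F. Yeadon, Ergodic theorems for semifinite von Neumann algebras, I, J. London Math. Soc. (2) 16 (1977), 326--332.

\end{thebibliography}
\end{document}
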